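\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Gr}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\Cr}{\mathrm C^*_{\mathrm r}}
\newcommand{\Ce}{\mathrm C^*_{\mathrm{ess}}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

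\begin{document}

\title[The dichotomy without plain paradoxes]{The dichotomy for groupoid $\mathrm C^*$-algebras without plain paradoxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple, exact reduced $\mathrm C^*$-algebra of a twisted, topologically free \'etale groupoid with finite-dimensional metrisable unit space is stably finite or purely infinite. Nothing is assumed about the type semigroup, and the groupoid need not be amenable, ample or Hausdorff. Finite dimension is known to be necessary. We show that exactness is necessary as well: there is a minimal principal groupoid on the Cantor set whose reduced $\mathrm C^*$-algebra is finite but not stably finite. Such a groupoid exists for every countable, simple, conical refinement monoid without plain paradoxes, with that monoid as its type semigroup.
\end{abstract}

\maketitle

\section{Introduction}

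By Tarski's Theorem, the only obstruction to an invariant measure is a paradoxical decomposition. The corresponding alternative for simple $\mathrm C^*$-algebras is between stable finiteness and pure infiniteness, and R\o rdam~\cite{Ror} showed that it can fail. One may still hope that it holds for algebras that come from dynamical systems. The difficulty is that the absence of invariant measures only makes some \emph{multiple} of each open set properly infinite. Pure infiniteness asks this of the set itself.

Type semigroups isolate this difficulty. They were used for this purpose by R\o rdam--Sierakowski~\cite{RoS} for Cantor systems, and by B\"onicke--Li~\cite{BL} and Rainone--Sims~\cite{RaS} for ample groupoids. Kwa\'sniewski, Meyer and Prasad \cite[Theorem~B]{KMP} proved the dichotomy for simple reduced $\mathrm C^*$-algebras of twisted, topologically free \'etale groupoids whose type semigroup \emph{has plain paradoxes}, meaning that $(n+1)x\le nx$ implies $2x\le x$. See~\cite{ACHMT} for a conditional dichotomy for inverse semigroup crossed products.

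The hypothesis of plain paradoxes is now better understood. Following the work of Glasner--Liu~\cite{GL} on amenable groups, Elek--Tim\'ar~\cite{ET} (in the principal case) and Liu--Ma--Wu~\cite{LMW} proved comparison for minimal \emph{amenable ample} groupoids on the Cantor set. So the hypothesis is automatic there. Boldrini--Prasad~\cite{BP} showed that it fails for some minimal, topologically free Cantor actions of~$\mathbb F_\infty$. Keuppens--Mart\'inez~\cite{KeM} found an amenable, minimal, topologically principal groupoid model for R\o rdam's algebra, with an infinite-dimensional unit space. So the dichotomy itself fails in infinite dimension. This leaves the non-amenable ample groupoids, and the groupoids whose unit space has finite positive dimension. Our first result covers all of these whose $\mathrm C^*$-algebra is exact.

\begin{thmx}\label{thm:A}
Let $(\Gr,\LL)$ be a twisted, topologically free, not necessarily Hausdorff \'etale groupoid whose unit space~$X$ is metrisable and of finite covering dimension. If $\Cr(\Gr,\LL)$ is simple and exact, then it is either stably finite or purely infinite. It is purely infinite if and only if $X$ carries no nonzero invariant Radon measure.
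\end{thmx}

The theorem applies to the actions in~\cite{BP}, so it cannot be proved by verifying plain paradoxes. We show instead that the missing comparisons appear in the Cuntz semigroup (Theorem~\ref{thm:comparison}). For ample groupoids this also gives a result without simplicity (Corollary~\ref{cor:ample}).

\begin{corx}\label{cor:B}
\begin{enumerate}
\item A separable, simple, exact $\mathrm C^*$-algebra that has a Cartan subalgebra with finite-dimensional spectrum is stably finite or purely infinite.
\item Let an exact discrete group~$\Gamma$ act minimally and topologically freely on a finite-dimensional compact metrisable space~$X$. Then $\mathrm C(X)\rtimes_{\mathrm r}\Gamma$ is purely infinite if and only if there is no invariant probability measure. In particular, it is a Kirchberg algebra if\/ $\Gamma$ is countable and non-amenable and the action is amenable.
\end{enumerate}
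\end{corx}

The last statement settles the finite-dimensional case of \cite[Problem~XXXII(2)]{STW}. It was known for Cantor spaces \cite{ET,LMW} and for special classes of groups~\cite{GGKN}.

One would like to drop exactness from Theorem~\ref{thm:A}, at least for ample groupoids. Our second main result shows that this is impossible. Let $S(\Gr)$ denote the type semigroup of an ample groupoid as in \cite{BL,RaS}.

\begin{thmx}\label{thm:C}
Let $M$ be a countable, simple, conical refinement monoid, not isomorphic to $0$ or~$\N$, and let $u\in M\setminus\{0\}$. There is a second countable, Hausdorff, minimal, principal \'etale groupoid~$\Gr$ on the Cantor set~$X$ such that $(S(\Gr),[1_X])\cong(M,u)$ and, for all clopen $U,V\subseteq X$,
\[
1_U\precsim 1_V\text{ in }\Cr(\Gr)\quad\Longleftrightarrow\quad [1_U]\le[1_V]\text{ in }S(\Gr).
\]
\end{thmx}

\begin{corx}\label{cor:D}
A countable, simple, conical refinement monoid $M\ne0$ has plain paradoxes if and only if $\Cr(\Gr)$ is stably finite or purely infinite for every minimal, principal, Hausdorff ample groupoid with $S(\Gr)\cong M$. There is such a groupoid on the Cantor set for which $\Cr(\Gr)$ is finite and $M_2(\Cr(\Gr))$ is properly infinite.
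\end{corx}

Thus neither exactness nor finite dimension can be removed from Theorem~\ref{thm:A}. Among conditions on the monoid $S(\Gr)$ alone, the one in~\cite{KMP} is the weakest possible. Our examples are not presented as transformation groupoids, and we do not decide the dichotomy for crossed products by non-exact groups or on infinite-dimensional spaces.

Several ingredients have precedents. Rounding a fractional matching along cycles is standard in matching theory; see~\cite{BKS} for its use in measurable combinatorics. Lemma~\ref{lem:local} is a variant of the fact that exactness implies property~A, due to Ozawa~\cite{Oz} for groups and to Nishikawa~\cite{Nis} for partial translations. Monoid-valued measures and generic actions preserving them come from \cite{Weh2,BP}. The duality in Proposition~\ref{prop:inertia} is in the spirit of the Positivstellensatz in~\cite{HMP}, and the use of Gaussians to reach permutation representations is modelled on~\cite{LS}.

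The paper is organised as follows. Section~\ref{sec:prelim} recalls what we need from~\cite{KMP}. Section~\ref{sec:matchings} contains four lemmas on weighted graphs, dimension and exactness. They are combined in Section~\ref{sec:dichotomy} to prove Theorem~\ref{thm:A}. Section~\ref{sec:free} shows that an operator for a free group action either produces an equidecomposition or has an approximate kernel on a finite graph. Section~\ref{sec:realisation} inserts all these graphs into one groupoid.

\section{Type semigroups and twisted groupoid $\mathrm C^*$-algebras}\label{sec:prelim}

We use the terminology of~\cite{KMP}. Let $(\Gr,\LL)$ be a twisted \'etale groupoid with locally compact Hausdorff unit space~$X$. The algebra $\Cr(\Gr,\LL)$ acts faithfully by convolution on $\ell^2(\Gr,\LL)$, where we fix unit vectors $\delta_\gamma\in\LL_\gamma$. Let $\B$ be an inverse semigroup basis of precompact, $\sigma$-compact bisections that trivialise~$\LL$, for instance the set of all such bisections. Put $\OO=\B\cap 2^X$.

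The type semigroup $S_\B(\Gr)$ consists of classes of finite sums of functions~$1_U$ with $U\in\OO$. Here $[f]\le[g]$ if for each $k\ll f$ there are $B_1,\dots,B_m\in\B$ with $k\le\sum1_{s(B_i)}$ and $\sum1_{r(B_i)}\le g$. There is an order-preserving homomorphism~$\Psi$ from $S_\B(\Gr)$ to the Cuntz semigroup $W(\Cr(\Gr,\LL))$ with $\Psi[1_U]=[f_U]$, where $f_U\in\mathrm C_0(X)^+$ has open support~$U$. We write $x<_sy$ if $(n+1)x\le ny$ for some $n\ge1$. A nonzero~$x$ is \emph{paradoxical} if $x<_sx$. Then $lx\le nx$ for some~$n$ and all~$l$.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item If $S_\B(\Gr)$ has no nontrivial state, then all its nonzero elements are paradoxical.
\item Let $\Cr(\Gr,\LL)$ be simple. Then $\Gr$ is minimal and $S_\B(\Gr)$ is simple. Stable finiteness of $\Cr(\Gr,\LL)$, existence of a nontrivial state on $S_\B(\Gr)$, and existence of a nonzero invariant Radon measure are equivalent.
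\item Let $\Gr$ be residually topologically free and $(\Gr,\LL)$ essentially exact. Assume that $\Gr$ is minimal or that $\OO$ consists of compact open sets. If $f_U$ is properly infinite in $\Ce(\Gr,\LL)$ for all nonempty $U\in\OO$, then $\Ce(\Gr,\LL)$ is purely infinite.
\end{enumerate}
\end{theorem}

Part~(1) is Tarski's Theorem and~(2) is in \cite[Corollary~5.7 and Theorem~6.5]{KMP}. Part~(3) is \cite[Theorem~1]{KM}, in the form used to prove \cite[Theorem~6.1]{KMP}.

\section{Fractional matchings and exactness}\label{sec:matchings}

Our graphs are bipartite, with \emph{left} and \emph{right} vertices. Two parallel edges count as a cycle. Given weights on the edges, the \emph{degree} of a vertex is the total weight of its edges.

\subsection{Weighted graphs}

\begin{lemma}\label{lem:forest}
Let a finite bipartite forest carry weights $w_e>0$ with all left degrees at least~$N\ge2$ and all right degrees at most $N-1$. Let $b$ be a matrix, with columns indexed by left and rows by right vertices, that is supported on the edges and satisfies $\abs{b_e}^2=w_e(N-w_e)$. Then $\norm{b\xi}^2\ge\norm\xi^2/(4N)$ for all~$\xi$.
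\end{lemma}

\begin{proof}
Root each component at a left vertex and put $c=1/(2N)$. Let $y$ be a right vertex with parent~$x_0$ and children $x_1,\dots,x_p$, joined to it by edges with weights $w_0,\dots,w_p$. Put $t_j=N-w_j-c$. The Cauchy--Schwarz inequality gives
\[
w_0(N-w_0)\abs{\xi(x_0)}^2\le\Bigl(\frac12+\sum_{j\ge1}\frac{w_j(N-w_j)}{t_j}\Bigr)\Bigl(2\abs{b\xi(y)}^2+\sum_{j\ge1}t_j\abs{\xi(x_j)}^2\Bigr).
\]
We have $(N-w_j)/t_j\le1+1/(2N-1)$ and $\sum_{j\ge1}w_j\le N-1-w_0$. So the first factor on the right is at most $N-w_0$, and
\[
w_0\abs{\xi(x_0)}^2-\sum_{j\ge1}t_j\abs{\xi(x_j)}^2\le2\abs{b\xi(y)}^2.
\]
Sum over~$y$. If the parent edge of a left vertex~$x$ has weight~$w$, then $\abs{\xi(x)}^2$ gets a coefficient of at least $(N-w)-(N-w-c)=c$. A root gets at least~$N$. Hence $c\norm\xi^2\le2\norm{b\xi}^2$.
\end{proof}

Partial bijections $\theta_i\colon D_i\to Y$, $1\le i\le m$, of a set~$Y$ define a bipartite graph on two copies of~$Y$. Its edge set is $E=\bigsqcup D_i$, and the edge $(i,x)$ joins the left vertex~$x$ to the right vertex $\theta_i(x)$. At each vertex there is at most one edge with a given index~$i$.

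\begin{lemma}\label{lem:cycles}
Let $Y$ be a zero-dimensional compact Hausdorff space and let the~$\theta_i$ be homeomorphisms between clopen subsets. Let $w\colon E\to[0,\infty)$ be locally constant, $R\in\N$ and $\eta>0$. There is a locally constant $w'\colon E\to[0,\infty)$ with the same right degrees as~$w$, and the same left degrees up to~$\eta$, whose support contains no cycle of length at most~$R$.
\end{lemma}

\begin{proof}
We never enlarge the support. By induction, it suffices to remove the cycles of length~$k$, with arbitrarily small error, when the support has no shorter cycles. In that case the $k$-cycles in the support are the closed walks of length~$k$ in which cyclically consecutive edges have different indices. With a left starting vertex marked, they form a compact subset of~$E^k$.

Fix such a cycle and a small clopen neighbourhood~$W$ of its starting vertex. Following the same indices from $x\in W$ gives a walk $e_1(x),\dots,e_k(x)$ that ends at a left vertex $\theta(x)$. Here $\theta$ is a homeomorphism onto a clopen set, each~$e_l$ is injective, and the sets $e_l(W)$ are disjoint if $W$ is small enough. Finitely many such families contain all $k$-cycles. We treat them one after the other, so it suffices to treat one.

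Put $c(x)=\min_{l\text{ odd}}w(e_l(x))$ if $x\in W$ and $w(e_l(x))>0$ for all~$l$, and $c(x)=0$ otherwise. Let $W_j$ be the clopen set of all~$x$ such that $\theta^l(x)$ is defined and $c(\theta^l(x))=c(x)$ for $\abs l\le j$. For a large integer~$L$, put
\[
t=\frac cL\sum_{j=1}^L1_{W_j}.
\]
Then $0\le t\le c$, and $t=c$ at the fixed points of~$\theta$. Moreover, $t$ vanishes outside $W\cap\theta(W)$, and $\abs{t(\theta(x))-t(x)}\le\max c/L$ for $x\in W$.

For each $x\in W$, subtract $t(x)$ from the weight of $e_l(x)$ for odd~$l$, and add it for even~$l$. The weights stay nonnegative and locally constant, and the support does not grow. Each cycle in our family now has an edge of weight zero. The right degrees are unchanged. The left degree changes by $t(x)-t(\theta(x))$ at $\theta(x)$, and does not change outside $\theta(W)$.
\end{proof}

\subsection{Dimension and localisation}

We use the countable sum theorem and the second separation theorem of dimension theory \cite[Chapter~1]{Eng}. The latter says that in a separable metrisable space, two disjoint closed sets can be separated by an open set whose boundary misses a given zero-dimensional subspace.

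\begin{lemma}\label{lem:dim}
Let $Y$ be separable and metrisable with $\dim Y\le d$, and let $\theta_1,\dots,\theta_m$ be homeomorphisms between open subsets. Then $Y=Z_0\cup\dots\cup Z_d$, where each~$Z_j$ has dimension at most zero and is invariant under all $\theta_i^{\pm1}$.
\end{lemma}

\begin{proof}
Choose a countable basis whose members have boundaries of dimension at most $d-1$. Let $Y'$ be the union of the images of these boundaries under all words in the $\theta_i^{\pm1}$. Each image is locally closed, hence an $F_\sigma$-set. So $\dim Y'\le d-1$ by the sum theorem. The set $Z_d=Y\setminus Y'$ is invariant and has a basis of relatively clopen sets. Now apply induction to~$Y'$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $A\subseteq\mathbb B(\ell^2I)$ be an exact $\mathrm C^*$-algebra and let $\sim$ be a symmetric relation on the set~$I$. Suppose there are finitely many contractions in~$A$ such that, whenever $y\sim y'$, one of them maps~$\delta_y$ into $\mathbb T\delta_{y'}$. Then for all $C,\varepsilon>0$ there is $R\in\N$ with the following property.

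Let $h$ be a self-adjoint matrix supported on~$\sim$ with absolute row sums at most~$C$, and let $J\subseteq I$. If $\langle h\xi,\xi\rangle\ge c\norm\xi^2$ for all $\xi\in\ell^2J$ with at most~$R$ nonzero entries, then $\langle h\xi,\xi\rangle\ge(c-\varepsilon)\norm\xi^2$ for all $\xi\in\ell^2J$.
\end{lemma}

\begin{proof}
We may assume $1\in A$. Let $\delta>0$. The inclusion of~$A$ is nuclear \cite[Theorem~3.9.1]{BO}. So on our contractions it is approximated within~$\delta$ by a composite of unital completely positive maps $A\to M_n\to\mathbb B(\ell^2I)$. Dilating both maps, we write the composite as $a\mapsto W^*(\pi(a)\otimes1)W$. Here $W\colon\ell^2I\to H_1\otimes H_2$ is an isometry with range in $H_0\otimes H_2$, and $\dim H_0=n$.

View $W\delta_y$ as a Hilbert--Schmidt operator $T_y\colon\overline{H_2}\to H_0\subseteq H_1$, and put $\rho_y=T_y^*T_y$. This has trace one and rank at most~$n$. Bessel's inequality gives $\sum_y\rho_y\le n$. If $v$ is one of our contractions and $v\delta_y=\omega\delta_{y'}$ with $\abs\omega=1$, then $\norm{\pi(v)T_y-\omega T_{y'}}_2^2\le2\delta$. So $T_y^*\pi(v^*v)T_y$ is within $2\sqrt{2\delta}$ of~$\rho_{y'}$ in trace norm. It is also dominated by~$\rho_y$. Hence $\norm{\rho_y-\rho_{y'}}_1\le4\sqrt{2\delta}$.

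The kernel $\kappa(y,y')=\tr(\rho_y^{1/2}\rho_{y'}^{1/2})\in[0,1]$ is positive definite and equal to~$1$ on the diagonal. The Powers--St\o rmer inequality gives $\kappa(y,y')\ge1-2\sqrt{2\delta}$ for $y\sim y'$. The rank bound gives $\kappa(y,y')^2\le n\tr(\rho_y\rho_{y'})$, so that $\sum_{y'}\kappa(y,y')^2\le n^2$. By the Schur test, the matrix~$k$ with entries $\kappa(y,y')^4$ is a bounded positive operator. Deleting its entries with $\kappa<t$ changes it by at most $n^2t^2$ in norm, and leaves at most $n^2/t^2$ entries in each row and column.

So $k$ lies in the closure of the algebra of bounded real matrices with boundedly many nonzero entries in each row and column. Then so does~$k^{1/2}$. Take $\delta$ small, approximate $k^{1/2}$ by such a matrix and normalise the columns. We get $R\in\N$ and real unit vectors $\phi_y\in\ell^2I$ with $\langle\phi_y,\phi_{y'}\rangle\ge1-\varepsilon/C$ for $y\sim y'$, such that each $z\in I$ lies in the support of at most~$R$ of them.

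Given $\xi\in\ell^2J$, put $\xi_z(y)=\phi_y(z)\xi(y)$. Each $\xi_z$ has at most~$R$ nonzero entries, and $\sum_z\norm{\xi_z}^2=\norm\xi^2$. The sum $\sum_z\langle h\xi_z,\xi_z\rangle$ arises from $\langle h\xi,\xi\rangle$ by multiplying the entries of~$h$ by $\langle\phi_y,\phi_{y'}\rangle$. By the Schur test, the two differ by at most $\varepsilon\norm\xi^2$.
\end{proof}

\section{Pure infiniteness and stable finiteness}\label{sec:dichotomy}

The next theorem needs neither minimality nor topological freeness.

\begin{theorem}\label{thm:comparison}
Let $X$ be metrisable with $\dim X\le d$, and let $A=\Cr(\Gr,\LL)$ be exact. If $x<_sy$ in $S_\B(\Gr)$, then $\Psi(x)\le(d+1)\Psi(y)$ in $W(A)$.
\end{theorem}

\begin{proof}
Stabilising the groupoid replaces $A$ by $A\otimes\mathbb K$ and $X$ by $X\times\N$, and keeps the type semigroup. Afterwards, each of its elements is the class of an open set \cite[Sections 3 and~4]{KMP}. So we may assume $(n+1)[1_U]\le n[1_V]$ with $U,V\in\OO$. It suffices to prove $[f]\le(d+1)[f_V]$ for $f\in\mathrm C_0(X)^+$ with compact support $K\subseteq U$.

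\emph{Step 1: the choice of scale.} There are $B_1,\dots,B_m\in\B$ and compact sets $C_i\subseteq s(B_i)$ with
\[
\sum_i1_{C_i}\ge(n+1)1_K,\qquad\sum_i1_{r(B_i)}\le n1_V.
\]
Let $\theta_i\colon s(B_i)\to r(B_i)$ be the associated homeomorphisms. Choose compact neighbourhoods $C_i'\subseteq s(B_i)$ of~$C_i$. Choose sections $u_i\in\mathrm C_{\mathrm c}(B_i,\LL)$ with $\abs{u_i}\le1$, and $\abs{u_i}=1$ on the arrows with source in~$C_i'$.

For $\gamma,\gamma'\in\Gr$, write $\gamma\sim\gamma'$ if there are $i,i'$ with $r(\gamma)\in C_i'$, $r(\gamma')\in C_{i'}'$ and $B_i\gamma=B_{i'}\gamma'$. Then $u_{i'}^*u_i\delta_\gamma\in\mathbb T\delta_{\gamma'}$. Put $N=2n+1$. Lemma~\ref{lem:local} with $C=(d+1)m^2N^2$ and $\varepsilon=1/(8N)$ gives a number~$R$.

\emph{Step 2: weights without short cycles.} The open set $Y=\bigcup_i(s(B_i)\cup r(B_i))$ is separable and metrisable. Decompose it as in Lemma~\ref{lem:dim} and fix~$j$. Let $\mathcal R$ be the Boolean algebra of subsets of~$Y$ whose boundary in~$Y$ misses~$Z_j$. By the separation theorem, $\mathcal R$ separates points and contains sets~$D_i$ with $C_i\subseteq D_i\subseteq C_i'$. Since $Z_j$ is invariant and $C_i'$ is compact, a subset of~$D_i$ belongs to~$\mathcal R$ if and only if its image under~$\theta_i$ does. So the maps $\theta_i|_{D_i}$ extend to homeomorphisms between clopen subsets of the Stone space of~$\mathcal R$, which contains~$Y$ as an invariant subset.

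Apply Lemma~\ref{lem:cycles} on this Stone space, with the constant weight~$2$ and $\eta=1$, and restrict to~$Y$. We get functions $w_{ij}\colon Y\to[0,\infty)$, vanishing outside~$C_i'$, with the following properties:
\begin{itemize}
\item as weights on the edges $(i,x)$, they have left degree at least~$N$ on~$K$ and right degree at most $N-1$ everywhere;
\item their support contains no cycle of length at most~$2R$;
\item they are locally constant on an open set $O_j\supseteq Z_j$.
\end{itemize}

\emph{Step 3: the operators.} Let $Q$ be the compact relation consisting of all $(x,x')\in C_i'\times C_{i'}'$ with $\theta_i(x)=\theta_{i'}(x')$, for all $i,i'$. Let $Q^R(x)$ be the set of points reached from~$x$ in at most~$R$ steps of~$Q$. The set of $x\in K$ with $Q^R(x)\subseteq O_j$ is open in~$K$ and contains $K\cap Z_j$. Hence $K$ is covered by compact sets $K_0,\dots,K_d$ with $Q^R(K_j)\subseteq O_j$. Choose $\chi_j\in\mathrm C_{\mathrm c}(O_j,[0,1])$ equal to~$1$ on the compact set $Q^R(K_j)$. The functions $\chi_j\sqrt{w_{ij}(N-w_{ij})}$ are continuous, so we may define
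\[
b_j=\sum_{i=1}^mu_i\cdot\chi_j\sqrt{w_{ij}(N-w_{ij})}\in A,\qquad h=\sum_{j=0}^db_j^*b_j.
\]
The matrix of~$h$ is supported on~$\sim$ and has absolute row sums at most~$C$.

\emph{Step 4: the estimate.} Let $\xi$ be supported on a set $\Sigma\subseteq r^{-1}(K)$ of at most~$R$ arrows. We claim that $\langle h\xi,\xi\rangle\ge\norm\xi^2/(4N)$. The matrix~$h$ has no entries between different $\sim$-components of~$\Sigma$, so we may assume that $\Sigma$ is connected. Then $r(\Sigma)\subseteq Q^R(K_j)$ for some~$j$.

Form the graph with left vertex set~$\Sigma$ that has an edge of weight $w_{ij}(r(\gamma))$ from~$\gamma$ to $B_i\gamma$ whenever this weight is positive. The range map sends it to the graph of Step~2, and is injective on the edges at each vertex. A cycle would have length at most~$2R$. Its image would be a closed walk without backtracking, which is impossible. So our graph is a forest. Since $\chi_j=1$ on $r(\Sigma)$, Lemma~\ref{lem:forest} applies to $b_j|_{\ell^2\Sigma}$ and proves the claim.

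By the choice of~$R$, we get $\langle h\xi,\xi\rangle\ge\norm\xi^2/(8N)$ for all~$\xi$ supported in $r^{-1}(K)$. Thus $f^2\le8Nfhf$. Each $b_jb_j^*$ lies in $\overline{f_VAf_V}$ because $r(B_i)\subseteq V$. Therefore,
\[
[f]\le[h]\le\sum_j[b_j^*b_j]=\sum_j[b_jb_j^*]\le(d+1)[f_V].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:A}}]
If there is a nonzero invariant Radon measure, then $A=\Cr(\Gr,\LL)$ is stably finite by Theorem~\ref{thm:known}, and hence not purely infinite. Assume there is none. Then $S_\B(\Gr)$ is simple and all its nonzero elements are paradoxical. It follows that $x<_sy$ for all~$x$ and all $y\ne0$.

If $X$ had an isolated point, it would be a single discrete orbit by minimality, and the counting measure would be invariant. So each nonempty $U\in\OO$ contains $d+1$ disjoint nonempty open sets, where $d=\dim X$. Orbits are dense, so some nonempty $W\in\OO$ is moved into each of them by a bisection in~$\B$. Then $(d+1)[1_W]\le[1_U]$. Theorem~\ref{thm:comparison}, applied to $2[1_U]<_s[1_W]$, gives
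\[
2[f_U]\le(d+1)[f_W]\le[f_U].
\]
Since $A$ is simple, it equals $\Ce(\Gr,\LL)$. So it is purely infinite by Theorem~\ref{thm:known}.(3).
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:B}}]
For~(1), use Renault's groupoid model~\cite{Ren}. In~(2), the crossed product is simple and exact. An amenable action has a nuclear crossed product, and it has an invariant probability measure only if the group is amenable.
\end{proof}

For $d=0$ no multiplicity is lost in Theorem~\ref{thm:comparison}. This removes the assumption on the type semigroup from the $\mathrm C^*$-algebraic part of \cite[Theorem~6.2]{KMP} for ample groupoids with exact $\mathrm C^*$-algebra.

\begin{corollary}\label{cor:ample}
Let $\Gr$ be ample and residually topologically free with metrisable unit space, and let $(\Gr,\LL)$ be essentially exact. Assume that $\Cr(\Gr,\LL)$ is exact and equal to $\Ce(\Gr,\LL)$. Then it is purely infinite if and only if $X$ has no nontrivial invariant regular Borel measure.
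\end{corollary}

\begin{proof}
Let $\B$ consist of the compact open bisections. Then states on $S_\B(\Gr)$ correspond to invariant regular Borel measures, and a nontrivial one gives a tracial state on a hereditary subalgebra \cite[Section~5]{KMP}. This rules out pure infiniteness. If there is none, then $2x<_sx$ for all~$x$. So $2\Psi(x)\le\Psi(x)$ by Theorem~\ref{thm:comparison}, and Theorem~\ref{thm:known}.(3) applies.
\end{proof}

\section{Free group actions that preserve a monoid-valued measure}\label{sec:free}

Fix $M$ and~$u$ as in Theorem~\ref{thm:C}. Every nonzero element of~$M$ is a sum of two nonzero elements. Otherwise, simplicity and refinement would give $M\cong\N$.

By Dobbertin's Theorem (\cite{Dob}, see also \cite[Chapter~4]{Weh2}), there are a zero-dimensional compact metrisable space~$X$ and a \emph{V-measure}~$\mu$ on its clopen sets with $\mu(X)=u$. That is, $\mu$ is $M$-valued and additive, it vanishes only at~$\emptyset$, and any decomposition $\mu(A)=a+b$ comes from a clopen partition of~$A$. Hence $X$ is a Cantor set. By back and forth, clopen sets of equal measure are related by a $\mu$-preserving homeomorphism. If they are disjoint, it extends to an involution of~$X$.

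Simplicity and refinement give the following two facts.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M1} If $A,A'$ are clopen and $A'\neq\emptyset$, then $A$ has a finite clopen partition each of whose pieces embeds $\mu$-preservingly into~$A'$.
\item\label{M2} Finitely many nonempty clopen sets contain nonempty clopen subsets of one common measure.
\end{enumerate}

Let $H$ be the group of $\mu$-preserving homeomorphisms of~$X$. For a finite clopen partition~$\PP$, let $H_\PP$ be the subgroup that preserves each member of~$\PP$. These subgroups form a neighbourhood basis of the identity for a Polish group topology. For a finite set~$S$, we view $\alpha\in H^S$ as an action of the free group~$F_S$. We write $gx$ for $\alpha_g(x)$ when $\alpha$ is understood.

\subsection{Fixed points}

\begin{lemma}\label{lem:free}
For $w\in F_S\setminus\{1\}$, the actions in which $w$ has no fixed point form a dense open subset of~$H^S$.
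\end{lemma}

\begin{proof}
Having no fixed point in a given clopen set is an open condition by compactness. We prove density by induction on the length. We may assume that $w=sw'$ is cyclically reduced with $s\in S$, and start from an action in which shorter nontrivial words have no fixed points. Choose a clopen partition whose members~$P$ satisfy $vP\cap P=\emptyset$ for all proper nonempty final segments~$v$ of~$w$. This persists under small perturbations. So it suffices to remove the fixed points from one member~$P$ at a time.

Replace $s$ by $\tau s$, where $\tau\in H$ is supported in~$P$. For $x\in P$, the path from~$x$ along~$w'$ does not return to~$P$ and does not begin with~$s^{-1}$. So it is unchanged, and the new action of~$w$ sends $x$ to $\tau wx$. We therefore need an arbitrarily small~$\tau$ with $\tau y\ne w^{-1}y$ for all $y\in P$. We construct it separately on each member~$Q$ of a fine partition of~$P$.

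By \ref{M2}, $Q$ contains two disjoint nonempty clopen sets $Q_0,Q_1$ of equal measure. By \ref{M1}, there is then a piecewise $\mu$-preserving finite covering map $Q\to Q_0$ with at least two points in each fibre. On one fibre, extend the partial injection induced by~$w^{-1}$ to a permutation, and compose it with a permutation without fixed points. The result differs from~$w^{-1}$ at each point of the fibre. The same permutation of the sheets works on nearby fibres. Patching over a clopen partition of~$Q_0$ gives~$\tau|_Q$.
\end{proof}

\subsection{Hermitian forms and equidecompositions}

A \emph{symbol} over~$S$ is a locally constant map $f\colon X\to\C^B$, where $B\subseteq F_S$ is a ball of positive radius around~$1$. For each action~$\alpha$, it defines an operator on $\ell^2(X)$ by
\[
(T_f^\alpha\xi)(x)=\sum_{g\in B}f_g(x)\,\xi(\alpha_gx).
\]
For $\zeta\in\C^B$, write $f(x)\cdot\zeta=\sum_gf_g(x)\zeta_g$.

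For the rest of this section, fix $\alpha\in H^S$, clopen sets $U,V$ with $\mu(U)\not\le\mu(V)$, and a symbol~$f$ that vanishes outside~$V$. Put
\[
E_x=\{\zeta\in\C^B:\zeta_g=0\text{ unless }gx\in U\},\qquad B_s=\{g\in B:gs\in B\}
\]
for $x\in X$ and $s\in S$. Define $p_s,q_s\colon\C^B\to\C^{B_s}$ by $(p_s\zeta)_g=\zeta_{gs}$ and $(q_s\zeta)_g=\zeta_g$. If $\zeta(x)=(\xi(gx))_{g\in B}$ for a function~$\xi$, then $p_s\zeta(x)=q_s\zeta(sx)$. The next proposition solves this relation, together with $T_f^\alpha\xi=0$, at the level of covariances.

\begin{proposition}\label{prop:inertia}
There is a nonzero finite Borel measure $\Gamma=\Gamma(x)\,\mathrm d\nu(x)$ on~$X$, with values in the positive semidefinite $B\times B$-matrices, such that the range of $\Gamma(x)$ is contained in $\{\zeta\in E_x:f(x)\cdot\zeta=0\}$ almost everywhere, and
\begin{equation}\label{eq:consistent}
(\alpha_s)_*(p_s\Gamma p_s^*)=q_s\Gamma q_s^*\qquad\text{for all }s\in S.
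\end{equation}
\end{proposition}

\begin{proof}
The continuous fields of Hermitian forms on $(E_x)_{x\in X}$ form a real Banach space, in which the positive definite fields form an open convex cone. Consider also the convex cone of all fields
\begin{equation}\label{eq:form}
\zeta\mapsto C\abs{f(x)\cdot\zeta}^2+\sum_{s\in S}\bigl(\phi_s(x)[p_s\zeta]-\phi_s(s^{-1}x)[q_s\zeta]\bigr),
\end{equation}
where $C\ge0$ and $\phi_s$ is a continuous field of Hermitian forms on~$\C^{B_s}$. If the two cones are disjoint, the Hahn--Banach Theorem gives a nonzero positive functional that vanishes on all fields~\eqref{eq:form}. Its representing measure is the required~$\Gamma$.

So assume that \eqref{eq:form} is positive definite for all~$x$. We will deduce $\mu(U)\le\mu(V)$. After a perturbation, each~$\phi_s$ is locally constant and all its principal minors are nonzero.

Call $(x,g)$ a \emph{variable at~$x$} if $g\in B$ and $gx\in U$. These are the coordinates on~$E_x$. Call $(s,x,g)$ a \emph{token} on the edge from~$x$ to~$sx$ if $g\in B_s$ and $gsx\in U$. The tokens on this edge are the coordinates on $p_sE_x=q_sE_{sx}$. The token $t=(s,x,g)$ corresponds to the two variables $(x,gs)$ and $(sx,g)$. Let $\lambda(t)$ be the one with the longer group element. By inspecting the last letter of that element, we see that $\lambda$ is a bijection from the tokens onto the variables $(x,g)$ with $g\neq1$.

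Fix a total order on~$B$ that refines word length. The \emph{rank} of a variable $(x,g)$ is~$g$, and the rank of a token~$t$ is that of $\lambda(t)$. The tokens on one edge have distinct ranks. Completing squares, starting from the highest rank, we write
\[
\phi_s(x)[\eta]=\sum_td_t\abs{\ell_t(\eta)}^2\qquad\text{for }\eta\in p_sE_x.
\]
Here $t$ runs through the tokens on the edge, $d_t$ is real and nonzero, and the linear form~$\ell_t$ involves only tokens of rank at most that of~$t$. Give $t$ to the end~$x$ of the edge if $d_t>0$, and to the end~$sx$ if $d_t<0$.

Now drop the negative squares from~\eqref{eq:form}. We find that $f(x)$ and the forms~$\ell_t$ for the tokens given to~$x$, composed with $p_s$ or~$q_s$ as appropriate, have no common nonzero zero in~$E_x$. So their coefficient matrix has a nonzero minor that uses all variables at~$x$. A nonzero term of this determinant assigns to each variable at~$x$, injectively, one of the forms in which it occurs. The form $f(x)$ can be used only if $x\in V$, and each token is given to one end only. Altogether, we get an injection
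\[
\iota\colon\{\text{variables}\}\to\{\text{tokens}\}\sqcup V.
\]
All choices can be made locally constant in~$x$.

Suppose that $\iota(v)=t$ is a token. Then $v$ corresponds to a token~$t'$ on the same edge, and
\[
\operatorname{rank}v\le\operatorname{rank}t'\le\operatorname{rank}t=\operatorname{rank}\lambda(t).
\]
Equality throughout forces $t'=t$ and $v=\lambda(t)$. So the partial injection $\lambda\circ\iota$ strictly increases the rank, except at its fixed points. A variable $(x,1)$ with $x\in U$ is not in its range. Hence the trajectory of $(x,1)$ contains no fixed point, and different $x\in U$ have disjoint trajectories. After at most $\abs B$ steps, the trajectory reaches a variable that $\iota$ maps into~$V$. This defines an injection $U\to V$ that is given by elements of~$F_S$ on the pieces of a finite clopen partition. Thus $\mu(U)\le\mu(V)$, a contradiction.
\end{proof}

\subsection{Finite models}

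Let $\PP$ be a finite clopen partition of~$X$. A \emph{$\PP$-model} for~$\alpha$ is a finite set~$\Omega$ with a partial injection $v\mapsto sv$ for each $s\in S$ and with labels $P(v)\in\PP$, such that $\alpha_s(P(v))\cap P(sv)\ne\emptyset$ whenever $sv$ is defined. A \emph{copy} of~$\Omega$ in an action $\beta\in H^S$ is an injection $j\colon\Omega\to X$ with $j(v)\in P(v)$ for all~$v$, and $j(sv)=\beta_sj(v)$ whenever $sv$ is defined.

\begin{proposition}\label{prop:model}
Let $f$ and $1_U$ be constant on the members of~$\PP$. There is a $\PP$-model~$\Omega$ for~$\alpha$ such that, for every action~$\beta$ that contains a copy of~$\Omega$, some $\xi\in\ell^2(U)$ satisfies $\norm{T_f^\beta\xi}<\frac12\norm\xi$.
\end{proposition}

\begin{proof}
Take $\Gamma$ from Proposition~\ref{prop:inertia}. By~\eqref{eq:consistent}, the total mass $\Gamma_{gg}(X)$ does not depend on $g\in B$. We normalise it to~$1$. Let $\mathcal N_C$ be the centred complex Gaussian measure with covariance~$C$. Define a measure on $X\times(\C^B\setminus\{0\})$ by
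\[
m=\int_X\int_0^\infty\delta_x\otimes\mathcal N_{t\Gamma(x)}\,\frac{\mathrm dt}{t^2}\,\mathrm d\nu(x).
\]
The inner integral is homogeneous of degree one in $\Gamma(x)$. So $m$ depends only on the measure~$\Gamma$, and not on~$\nu$. Linear images of Gaussians are Gaussian. Hence \eqref{eq:consistent} implies that the images of~$m$ under
\begin{equation}\label{eq:marginals}
(x,\zeta)\mapsto(sx,p_s\zeta)\qquad\text{and}\qquad(x,\zeta)\mapsto(x,q_s\zeta)
\end{equation}
agree on $X\times(\C^{B_s}\setminus\{0\})$. Almost everywhere, $\zeta\in E_x$ and $f(x)\cdot\zeta=0$. Integrating over~$t$ first gives $m\{\abs{\zeta_g}>r\}=r^{-2}$ for all $g\in B$ and $r>0$.

Let $L>4$. For $z\in\C$ with $\abs z\le L$, define $z^\flat$ by rounding the real and imaginary parts towards zero to integers. For $\abs z>L$, put $z^\flat=0$. Apply this to vectors coordinatewise. Then $\zeta^\flat=0$ if $\norm\zeta_\infty<1$. The set where $1\le\norm\zeta_\infty\le L$ has measure at most~$\abs B$, and there $f(x)\cdot\zeta^\flat=f(x)\cdot(\zeta^\flat-\zeta)$ is bounded independently of~$L$. The set where $\norm\zeta_\infty>L$ has measure at most $\abs BL^{-2}$, and there $f(x)\cdot\zeta^\flat=O(L)$. So $\int\abs{f(x)\cdot\zeta^\flat}^2\,\mathrm dm$ is bounded in~$L$. In contrast, $\int\abs{\zeta_1^\flat}^2\,\mathrm dm\ge\frac12\log(L/4)$. Fix $L$ so large that
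\begin{equation}\label{eq:small}
\int\abs{f(x)\cdot\zeta^\flat}^2\,\mathrm dm<\frac14\int\abs{\zeta^\flat_1}^2\,\mathrm dm.
\end{equation}

The \emph{pattern} of $(x,\zeta)$ assigns to $g\in B$ the member of~$\PP$ containing~$gx$ and the value~$\zeta_g^\flat$. Call a pattern \emph{nonzero} if one of its values is. There are finitely many nonzero patterns, and each has finite mass. Apply $p_s$ and~$q_s$ to patterns as to vectors. By~\eqref{eq:marginals}, for each nonzero pattern~$\omega'$ on~$B_s$, the patterns~$\omega$ with $p_s\omega=\omega'$ have the same total mass as those with $q_s\omega=\omega'$. These are homogeneous linear equations with integer coefficients, and \eqref{eq:small} is a strict homogeneous linear inequality. So we may replace the positive masses of nonzero patterns by positive integers and keep all these conditions.

Let $\Omega$ contain this number of points~$v$ for each such pattern~$\omega(v)$. For each $s$ and each nonzero~$\omega'$, let $v\mapsto sv$ be a bijection from the points with $p_s\omega(v)=\omega'$ onto those with $q_s\omega(v)=\omega'$. Let $P(v)$ be the member of~$\PP$ that $\omega(v)$ assigns to~$1$, and let $z_g(v)$ be its value at~$g$. This is a $\PP$-model, because $\omega(v)$ is the pattern of some $(x,\zeta)$, and then $x\in P(v)$ and $sx\in P(sv)$. By construction, for each letter $s\in S\cup S^{-1}$,
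\begin{equation}\label{eq:walk}
z_g(v)\ne0\text{ and }gs^{-1}\in B\quad\Longrightarrow\quad sv\text{ is defined and }z_{gs^{-1}}(sv)=z_g(v).
\end{equation}

Identify $\Omega$ with a copy in~$\beta$. Put $\xi=z_1$ on~$\Omega$ and $\xi=0$ elsewhere. Then $\xi\in\ell^2(U)$. We apply \eqref{eq:walk} along the reduced words for $g$ and~$g^{-1}$. If $v\in\Omega$ and $z_g(v)\ne0$, this gives $\xi(\beta_gv)=z_g(v)$. If $\xi(\beta_gx)\ne0$, it gives $x\in\Omega$ and $z_g(x)=\xi(\beta_gx)$. Thus $(\xi(\beta_gx))_{g\in B}$ equals $z(x)$ for $x\in\Omega$ and vanishes otherwise. The integer version of~\eqref{eq:small} now says that $\norm{T^\beta_f\xi}^2<\frac14\norm\xi^2$.
\end{proof}

\section{Realising monoids by principal groupoids}\label{sec:realisation}

Containing a copy of a model is not an open condition, because the cycles of the model must close exactly. We make it open by changing the generators.

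An \emph{extension} of a nonempty open set $\UU\subseteq H^S$ consists of a finite set~$S'$, a nonempty open set $\UU'\subseteq H^{S'}$ and locally constant maps $c_s\colon X\to F_{S'}$ for $s\in S$, such that
\[
\Phi(\alpha)_s(x)=\alpha_{c_s(x)}(x)
\]
defines a map $\Phi\colon\UU'\to\UU$. This map is continuous. Shrinking~$\UU$ and adding a generator are examples.

For any $g\in F_S$, we have $\Phi(\alpha)_g(x)=\alpha_{c_g(x)}(x)$ with a locally constant map~$c_g$. It depends on~$\alpha$ only through the images of finitely many clopen sets. So it is independent of~$\alpha$ after shrinking~$\UU'$. In the same way, after shrinking~$\UU'$, a symbol~$f$ over~$S$ gives a symbol~$f'$ over~$S'$ with $T_f^{\Phi(\alpha)}=T_{f'}^\alpha$ for all $\alpha\in\UU'$. It vanishes wherever $f$ does. These remarks also apply to composites of extensions.

\begin{lemma}\label{lem:insert}
Let $\UU\subseteq H^S$ be open and nonempty, let $\mu(U)\not\le\mu(V)$, and let $f$ be a symbol that vanishes outside~$V$. There is an extension $\Phi\colon\UU'\to\UU$ such that for every $\alpha'\in\UU'$, some $\xi\in\ell^2(U)$ satisfies $\norm{T_f^{\Phi(\alpha')}\xi}<\frac12\norm\xi$.
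\end{lemma}

\begin{proof}
Pick $\alpha\in\UU$. Choose $\PP$ so fine that $\prod_sH_\PP\alpha_sH_\PP\subseteq\UU$ and that Proposition~\ref{prop:model} gives a model~$\Omega$. Call $(s,v)$ an edge if $sv$ is defined.

Choose pairwise disjoint nonempty clopen sets $Y$, $Y_v\subseteq P(v)$ for $v\in\Omega$, and $Z_{s,v}\subseteq P(v)\cap\alpha_s^{-1}P(sv)$ for the edges, such that no $\alpha_s(Z_{s,v})$ meets any~$Y_{v'}$. Small neighbourhoods of suitable points will do. By~\ref{M2}, we may assume that they all have the same measure. Let $t_v\in H$ map $Y$ onto~$Y_v$. Let $\sigma_s\in H_\PP$ swap $Y_v$ with $Z_{s,v}$ for all edges $(s,v)$. Let $\tau_s\in H_\PP$ swap $\alpha_s(Z_{s,v})$ with $Y_{sv}$, using the homeomorphism that makes $\beta_s=\tau_s\alpha_s\sigma_s$ satisfy $\beta_st_v=t_{sv}$ on~$Y$. Then $\beta\in\UU$.

Let $S'=S\sqcup\Omega$ and $\beta'=(\beta,(t_v))\in H^{S'}$. Write $[v]$ for the generator given by $v\in\Omega$. Put $c_s=[sv][v]^{-1}$ on~$Y_v$ for each edge $(s,v)$, and $c_s=s$ elsewhere. Every $\alpha'$ near~$\beta'$ satisfies $\alpha'_{[v]}(Y)=Y_v$ for all~$v$, and $\alpha'_s(Y_v)=Y_{sv}$ for all edges. So $\Phi(\alpha')\in H^S$. Since $\Phi(\beta')=\beta$, we get an extension on a neighbourhood~$\UU'$ of~$\beta'$. For any $\alpha'\in\UU'$ and $y\in Y$, the map $v\mapsto\alpha'_{[v]}(y)$ is a copy of~$\Omega$ in $\Phi(\alpha')$.
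\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:C}}]
Starting from $\UU_0=H$, we build a sequence of extensions $\Phi_n\colon\UU_{n+1}\to\UU_n$ with $\UU_n\subseteq H^{S_n}$. Each step performs one of the following tasks.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Given $k\le n$ and $g\in F_{S_k}$, shrink~$\UU_n$ so that $g$ acts through a fixed locally constant map $c_g\colon X\to F_{S_n}$, and so that the nontrivial values of~$c_g$ have no fixed points. This is possible by Lemma~\ref{lem:free}.
\item Given disjoint clopen sets $A,A'$ of equal measure, add a generator and require it to map $A$ onto~$A'$.
\item Given $k\le n$, clopen sets with $\mu(U)\not\le\mu(V)$, and a symbol over~$S_k$ with entries in $\mathbb Q[\mathrm i]$ that vanishes outside~$V$, rewrite the symbol over~$S_n$ and apply Lemma~\ref{lem:insert}.
\end{enumerate}
Each $k$ gives countably many tasks, so we may arrange that every task is performed at some step.

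Fix complete metrics on the spaces $H^{S_k}$. After each step, shrink $\UU_{n+1}$ so that $\Phi_n$ is defined on its closure and maps it into~$\UU_n$, and so that its image in $H^{S_k}$ has diameter at most~$2^{-n}$ for all $k\le n+1$. For fixed~$k$, the images of the~$\UU_n$ in $H^{S_k}$ decrease and converge to a point~$\alpha^k$. Continuity gives $\alpha^k=\Phi_k(\alpha^{k+1})\in\UU_k$.

The orbit equivalence relations of the actions~$\alpha^k$ increase with~$k$. Let $\Gr$ be their union. Each $\alpha^k_g$ is piecewise given by elements of~$\alpha^{k+1}$, and its fixed point set is clopen by~(a). So the graphs of any two such maps agree over a clopen set. The graphs of their restrictions to clopen sets therefore form a countable basis for a topology that makes $\Gr$ a principal ample groupoid. It is Hausdorff because it injects continuously into $X\times X$. It preserves~$\mu$, which thus induces a homomorphism $S(\Gr)\to M$.

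Clopen sets $A,A'$ of equal measure are equidecomposable in~$\Gr$. To see this, let $\theta\colon A\to A'$ be a $\mu$-preserving homeomorphism and $x\in A$. Choose a nonempty clopen set~$D$ that contains neither $x$ nor $\theta(x)$. By~\ref{M1}, every small enough clopen neighbourhood~$W$ of~$x$ has the measure of some clopen $D'\subseteq D$, and $W$ and $\theta(W)$ miss~$D$. By~(b), both are equidecomposable with~$D'$. Compactness of~$A$ proves the claim.

Together with~\ref{M1}, the claim shows that $\Gr$ is minimal. Together with refinement and the V-measure property, it shows that $S(\Gr)\to M$ is injective. This map is surjective because each element of~$M$ is a sum of elements below~$u$.

It is clear that $[1_U]\le[1_V]$ implies $1_U\precsim1_V$. Conversely, let $v=1_Vv\in\Cr(\Gr)$ satisfy $v^*v=1_U$. As $\Gr$ is principal, its regular representations are its representations on the orbits in $\ell^2(X)$. The operators $T_f^{\alpha^k}$ for symbols with entries in $\mathbb Q[\mathrm i]$ are dense in $\Cr(\Gr)$. So $\norm{v-T^{\alpha^k}_f}<\frac12$ for some~$k$ and some such~$f$ that vanishes outside~$V$. Then $\norm{T_f^{\alpha^k}\xi}\ge\frac12\norm\xi$ for all $\xi\in\ell^2(U)$. By~(c), this forces $\mu(U)\le\mu(V)$.
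\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:D}}]
If $M$ has plain paradoxes, the dichotomy holds by \cite[Theorem~B]{KMP}. Otherwise $M\not\cong\N$, and there is $x\in M$ with $2x\not\le x$ such that $nx$ is properly infinite for some~$n$. Apply Theorem~\ref{thm:C} with $u=2x$, and choose a clopen set~$V$ of type~$x$. Then $1\not\precsim1_V$ in the simple algebra $\Cr(\Gr)$. An infinite projection in a simple $\mathrm C^*$-algebra dominates every projection, so $1_V$ is finite. The restriction~$\Gr_V$ is minimal and principal, and it has type semigroup~$M$. The algebra $\Cr(\Gr_V)=1_V\Cr(\Gr)1_V$ is finite, while $M_n(\Cr(\Gr_V))$ is properly infinite.

It remains to find an example with $n=2$. By Wehrung's embedding theorem~\cite{Weh1}, every simple conical monoid order-embeds into a simple conical refinement monoid. Apply this to $\{0,x,2x\}$ with $3x=2x$. Then pass to a countable submonoid containing~$x$ that is closed under witnesses for refinement and simplicity. In it, $4x=2x\not\le x$.
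\end{proof}

\begin{remark}
The algebras that violate the dichotomy in Corollary~\ref{cor:D} are not exact, by Theorem~\ref{thm:A}. The two proofs locate the role of exactness precisely. Lemmas \ref{lem:forest} and~\ref{lem:cycles} always give operators that are bounded below on vectors with small support. The models inserted in Section~\ref{sec:realisation} carry approximate kernel vectors with large support, and Lemma~\ref{lem:local} excludes these in the exact case.
\end{remark}

\end{document}
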